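# EFFECTIVE UNIFORMITY AND INDEPENDENCE OF ℓ IN ÉTALE COHOMOLOGY

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a locally closed subvariety of $\mathbf P^n$, defined in degree $d$ over an algebraically closed field of characteristic $p$. When $X$ is singular or not proper, it is not known in general whether its $\ell$-adic Betti numbers are independent of $\ell$, or whether its $\mathbb Z_\ell$-cohomology is torsion-free for almost all $\ell$. We construct an explicit integer $\Delta$, depending only on $n$ and $d$, such that for $p\nmid\Delta$ the variety $X$ has the integral cohomology of a complex variety, with or without supports. Both properties follow, with a bound on the torsion. This answers a question of F. Orgogozo. The proof rests on an effective uniform constructibility theorem, whose strata have degree polynomial in $d$.

**Contents.** Introduction. 1. Definitions and algebraic preliminaries. 2. Cylindrical decompositions and nodal curves. 3. Direct image by an open immersion. 4. Exceptional characteristics. 5. Applications. Bibliography.

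## Introduction

**0.1.** Let $X$ be a variety over an algebraically closed field of characteristic $p>0$. The groups $\mathrm H^i(X,\mathbb Z_\ell)$ and $\mathrm H^i_c(X,\mathbb Z_\ell)$, for $\ell\ne p$, are expected to have ranks independent of $\ell$ and to be torsion-free for almost all $\ell$.

For $X$ proper and smooth, the first property follows from [Deligne 1980], and the second is due to O. Gabber ([Gabber 1983]; see [Orgogozo 2019, 6.2.2] for the non-projective case). Both are open in general. For compact supports, the first is equivalent to the independence of $\ell$ of homological equivalence [van Dobben de Bruyn 2020].

**0.2.** Direct images of the sheaves $\mathbb Z/m$ are constructible along a stratification that does not depend on $m$. This was proved in [Katz and Laumon 1985] away from finitely many characteristics, and in general in [Illusie 2010] and [Orgogozo 2019].

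Comparison with characteristic zero then gives a constant $C_{n,d}$ such that, for $p>C_{n,d}$, the Betti numbers of every hypersurface of degree $d$ in $\mathbf P^n$ are independent of $\ell$ (see also [Brünjes and Serpé 2008]). These arguments give no value for the constant. It is asked in [Orgogozo 2019, 6.2.5] whether it can be computed, even in principle. We show that one can take
$$C_{n,d}=\exp\Big((d+3n+3)^{20^{n+1}\binom{n+d}{n}}\Big).$$

**0.3.** Fix integers $n,d,r\ge1$ and put
$$N=r\tbinom{n+d}{n},\qquad \tau=r+d+3n+2,\qquad \sigma=\tau^{6^{n+1}},\qquad \mu=\sigma^{n^2+n+3}.$$
For fixed $n$, these numbers are polynomial in $d$ and $r$.

A **configuration** over a ring $R$ is a tuple $f=(f_1,\dots,f_r)$ of forms of degree $d$ in $R[x_0,\dots,x_n]$. Equivalently, it is an $R$-point of $\mathbf A^N=\operatorname{Spec}\mathbb Z[a_1,\dots,a_N]$. For $x\in\mathbf P^n_R$, let $I(x)=\{i: f_i(x)=0\}$.

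A set $B$ of subsets of $\{1,\dots,r\}$ is **convex** if $I\subseteq J\subseteq I'$ and $I,I'\in B$ imply $J\in B$. In that case
$$X_B(f)=\{x\in\mathbf P^n_R: I(x)\in B\}$$
is locally closed. We write $\pi_B$ for the projection to $\mathbf A^N$ of the universal $X_B$. For a polynomial $q$ with integer coefficients, $|q|$ is the sum of their absolute values.

**Theorem A** (effective uniformity). *There is an explicit set $\mathscr Q\subset\mathbb Z[a_1,\dots,a_N]$ of at most $\mu/\sigma$ polynomials, each with $\deg q\le\sigma$ and $|q|\le2^\sigma$, that has the following property. For all $m\ge1$, all $i$ and all convex $B$, the sheaf $\mathrm R^i\pi_{B!}\mathbb Z/m$ is locally constant on each stratum*
$$\{q=0\text{ for }q\in E,\ \ q\ne0\text{ for }q\in\mathscr Q\smallsetminus E\}\qquad(E\subseteq\mathscr Q)$$
*of $\mathbf A^N[1/(m\,\sigma!)]$.*

**Theorem B** (transfer). *There is a computable integer $\Delta=\Delta(n,d,r)\ge1$, with*
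$$\log\Delta\le\tau^{20^{n+1}N},$$
*that has the following property. Let $f$ be a configuration over an algebraically closed field of characteristic $p>0$ not dividing $\Delta$. Then there are a configuration $f'$ over $\mathbb C$ and isomorphisms*
$$\mathrm H^i_c(X_B(f),\mathbb Z/m)\simeq\mathrm H^i_c(X_B(f')(\mathbb C),\mathbb Z/m),\qquad \mathrm H^i(X_B(f),\mathbb Z/m)\simeq\mathrm H^i(X_B(f')(\mathbb C),\mathbb Z/m)$$
*for all $i$, all convex $B$ and all $m$ prime to $p$, compatible with change of $m$.*

**Corollary C.** *Let $X=Y\smallsetminus Y'$, where $Y$ and $Y'$ are closed subsets of $\mathbf P^n$ defined by forms of degree at most $d$, over an algebraically closed field of characteristic $p\nmid\Delta(n,d,2n+2)$. Let $?\in\{\emptyset,c\}$.*

(i) *The dimension of $\mathrm H^i_?(X,\mathbb Q_\ell)$ does not depend on $\ell\ne p$.*

(ii) *One has $\prod_{\ell\ne p}\#\mathrm H^i_?(X,\mathbb Z_\ell)_{\rm tors}\le\exp\big((2d)^{c(n)}\big)$, where $c(n)$ is effective and depends only on $n$.*

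*If $X$ is a hypersurface of degree $d$, it suffices that $p\nmid\Delta(n,d,1)$.*

For fixed $n$, the number of excluded characteristics is thus at most exponential in a power of $d$. In Theorem B, a doubly exponential dependence of $\Delta$ on $r$ cannot be avoided (5.3).

**0.4.** Several effective results of a different kind are known. Explicit upper bounds for Betti numbers are given in [Katz 2001]. Over a field and for fixed $\ell$, degrees of stratifications are bounded in [Sawin et al. 2023]. The torsion of smooth projective varieties is studied in [Kweon and Venkatesh 2025].

**0.5.** We use neither resolution of singularities nor alterations. The variables are eliminated one at a time, as in the cylindrical decomposition of real algebraic geometry [Collins 1975]. This reduces Theorem A to families of punctured lines, where we use the results on tame sheaves of [Orgogozo 2019, §2]. The reduction to relative curves follows [Katz and Laumon 1985].

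For cohomology without supports, we use generic linear sections in the manner of P. Deligne [Th. finitude], together with theorems of O. Gabber and G. Laumon. Finally, arithmetic intersection theory bounds the characteristics in which a point of a stratum fails to lift.

**0.6.** We fall short of the conjectures in 0.1. The argument proceeds by lifting to characteristic zero and says nothing about the primes dividing $\Delta$. Non-liftable configurations exist in every odd characteristic (5.3), so removing this restriction would require a different idea.

## 1. Definitions and algebraic preliminaries

**1.1. Conventions.** A *trait* is the spectrum of a discrete valuation ring. "Lisse" means locally constant and constructible. We use freely base change for $\mathrm Rf_!$ and the invariance of cohomology under extension of algebraically closed fields.

A set of functions on a scheme is **steady** if each of its members is either zero or invertible.

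A finite set $\mathscr P$ of polynomials over $\mathbb Z$ has **size** at most $s$ if $\#\mathscr P\le s$ and each $g\in\mathscr P$ has total degree at most $s$ and satisfies $|g|\le2^s$.

**1.2. Subresultants.** Let $g,h\in A[x]$ have formal degrees $e,e'\ge1$, and let $0\le j<\min(e,e')$. Consider the map $(v,w)\mapsto vg+wh$ on pairs with $\deg v<e'-j$ and $\deg w<e-j$, and discard the coefficients of $1,\dots,x^{j-1}$. This gives a square matrix of order $e+e'-2j$. Denote its determinant by $\operatorname{sr}_j(g,h)$.

Suppose that $A$ is a field and that both leading coefficients are nonzero. Put $\delta=\deg\gcd(g,h)$.

- If $j<\delta$, the relation $(h/\gcd)g-(g/\gcd)h=0$ shows that $\operatorname{sr}_j=0$.
- If $j=\delta$, a combination $vg+wh$ of degree less than $j$ is zero. The degree bounds then force $v=w=0$, so $\operatorname{sr}_j\ne0$.

Hence $\delta$ is determined by which of the $\operatorname{sr}_j(g,h)$ vanish.

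**1.3. Elimination.** Let $A$ be a polynomial ring over $\mathbb Z$ and let $\mathscr P\subset A[x]$ be finite. The *truncations* of $g=\sum g_ix^i$ are the polynomials $\sum_{i\le e}g_ix^i$, of formal degree $e$, for $1\le e\le\deg_xg$. Define $\operatorname{El}(\mathscr P)\subset A$ to consist of:

- the coefficients of the members of $\mathscr P$;
- the $\operatorname{sr}_j(g,h)$, for truncations $g,h$ of members of $\mathscr P$;
- the $\operatorname{sr}_j(g,\partial_xg)$, for such truncations $g$ of formal degree at least $2$.

**Lemma.** *If $\mathscr P$ has size at most $s$, with $s\ge2$, then $\operatorname{El}(\mathscr P)$ has size at most $s^6$.*

*Proof.* There are at most $s^2$ truncations, so $\#\operatorname{El}(\mathscr P)\le s(s+1)+s^5+s^3\le s^6$. Each determinant has order at most $2s$ and entries of degree at most $s$, so its degree is at most $2s^2$. The entries in the image of a basis vector have total norm at most $s2^s\le4^s$. Since $|\cdot|$ is submultiplicative, each determinant has norm at most $2^{4s^2}$. $\square$

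**1.4. The set $\mathscr Q$.** Let $F_1,\dots,F_r\in\mathbb Z[a][x_0,\dots,x_n]$ be the universal forms. Introduce variables $u=(u_{ij})$, for $1\le i\le n$ and $0\le j\le n$, and the linear forms $l_i=\sum_ju_{ij}x_j$. The set
$$\mathscr P_{n+1}=\{F_1,\dots,F_r,\ l_1,\dots,l_n\}\cup\{x_j,\ x_j-1:0\le j\le n\}$$
has size at most $\tau$. For $j=n,\dots,0$, eliminate $x_j$ and put
$$\mathscr P_j=\operatorname{El}(\mathscr P_{j+1})\subset\mathbb Z[a,u][x_0,\dots,x_{j-1}].$$
By 1.3, all these sets have size at most $\sigma$.

Let $\mathscr Q\subset\mathbb Z[a]$ be the set of nonzero coefficients of the members of $\mathscr P_0$, regarded as polynomials in $u$. Then
$$\#\mathscr Q\le\sigma(\sigma+1)^{n(n+1)}\le\sigma^{n^2+n+2}=\mu/\sigma,$$
and each $q\in\mathscr Q$ satisfies $\deg q\le\sigma$ and $|q|\le2^\sigma$.

**1.5.** A configuration $f$ over a discrete valuation ring $(R,\mathfrak m)$ is **admissible** if $\sigma!$ is invertible in $R$ and each $q(f)$, for $q\in\mathscr Q$, is zero or a unit.

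Put $S=\operatorname{Spec}R$, and let $S'$ be the trait obtained by localizing $R[u]$ at $\mathfrak mR[u]$. A polynomial in $u$ whose coefficients are zero or units is itself zero or a unit on $S'$. Thus *if $f$ is admissible, $\mathscr P_0$ is steady on $S'$.*

## 2. Cylindrical decompositions and nodal curves

**2.1. Lemma.** *Let $\mathscr P\subset A[x]$ have size at most $\sigma$. Let $C$ be a connected regular Noetherian $A[1/\sigma!]$-scheme on which $\operatorname{El}(\mathscr P)$ is steady. Let $D\subset\mathbf A^1_C$ be the reduced union of the zero loci of those members of $\mathscr P$ that are not identically zero.*

*Then $D$ is finite étale over $C$, and its connected components have degree at most $\sigma$. The set $\mathscr P$ is steady on each of them and on $\mathbf A^1_C\smallsetminus D$.*

*Proof.* Let $g\in\mathscr O(C)[x]$ be the image of a member of $\mathscr P$. Its coefficients are zero or invertible. So either $g$ is zero or a unit, or it is the image of a truncation of degree $e\ge1$ with invertible leading coefficient. Consider the last case.

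Since $e!$ is invertible, the number of distinct roots of $g$ in a geometric fibre is $e-\deg\gcd(g,\partial_xg)$. By 1.2 this number is constant on $C$.

Let $g_1$ be the monic squarefree part of $g$ over the function field of $C$. It is separable because $e!$ is invertible. As $C$ is normal, $g_1\in\mathscr O(C)[x]$, and $g_1\mid g\mid g_1^e$ in this ring. So $g_1$ has $\deg g_1$ distinct roots in every fibre, and $V(g_1)$ is finite étale over $C$.

After a connected finite étale base change, each such $g$ is a unit times $\prod(x-\alpha_i)^{m_i}$, with $\alpha_i-\alpha_{i'}$ invertible for $i\ne i'$. Let $h$ be another one, with roots $\beta_j$ of multiplicities $n_j$. At a point $c$ of the base,
$$\deg\gcd(g,h)=\sum_{\alpha_i(c)=\beta_j(c)}\min(m_i,n_j).$$
The left side is constant by 1.2. Hence each $\alpha_i-\beta_j$ is zero or invertible. After this base change, $D$ is therefore a disjoint union of sections, and each $V(g_1)$ is a union of some of them. All the assertions follow. $\square$

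**2.2. Cells.** Let $f$ be admissible, with $S'$ as in 1.5. We construct finite partitions of the spaces $\mathbf A^j_{S'}$, for $0\le j\le n+1$, into **cells**. These are connected locally closed subschemes, smooth over $S'$, on which $\mathscr P_j$ is steady.

For $j=0$ the only cell is $S'$. Given a cell $C\subseteq\mathbf A^j_{S'}$, apply 2.1 to $\mathscr P_{j+1}$. The cells above $C$ are the components of $D$ and the complement $\mathbf A^1_C\smallsetminus D$.

**2.3. Tameness.** Fix $m$ invertible on $S$. Call a sheaf of $\mathbb Z/m$-modules on a scheme $X$ **tame** if the following holds. For every strictly henselian discrete valuation ring $V$ in which $m\,\sigma!$ is invertible, with fraction field $L$, and every morphism $\operatorname{Spec}L\to X$, the wild inertia group acts trivially on the stalk. The morphism is not required to extend to $V$.

Tameness is stable under pullback and subquotients. It is also stable under extensions, because the wild inertia group has order prime to $m$.

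We use the following case of [Orgogozo 2019, 2.1.3, 2.2.3, 2.3.1].

> Let $T$ be a regular Noetherian scheme on which $m$ is invertible. Suppose either that $T^\circ=T$, or that $T$ is a trait with generic point $T^\circ$. Let $Y\to T$ be a projective nodal curve, smooth over $T^\circ$. Let $D$ be a divisor in its smooth locus that is étale over $T$, and put $Y^\circ=Y_{T^\circ}\smallsetminus D$. Let $\mathscr L$ be a lisse sheaf of $\mathbb Z/m$-modules on $Y^\circ$, tamely ramified at the maximal points of $Y\smallsetminus Y^\circ$. Then the sheaves $\mathrm R^i(Y^\circ\to T^\circ)_!\mathscr L$ are lisse. In the second case they are also tamely ramified.

**2.4. Proposition.** *Let $\pi:\mathbf A^{j+1}_{S'}\to\mathbf A^j_{S'}$ be the projection. If a sheaf $\mathscr F$ of $\mathbb Z/m$-modules is tame and lisse on every cell, so is each $\mathrm R^i\pi_!\mathscr F$.*

*Proof.* Both conditions are stable under kernels, cokernels and extensions. By base change and excision, it suffices to treat the projection $C'\to C$ of one cell onto another, with $\mathscr F$ lisse and tame on $C'$. Let $D\subset\mathbf A^1_C$ be as in 2.2.

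*Lissity.* If $C'$ is a component of $D$, the projection is finite étale. Otherwise $C'$ is the complement in $\mathbf P^1_C$ of the étale divisor $D\cup\infty$. The sheaf $\mathscr F$ is tamely ramified at the maximal points of this divisor, so the first case of 2.3 applies.

*Tameness.* Let $\operatorname{Spec}L\to C$ be as in 2.3. The components of $D$ have degree at most $\sigma$, and $\sigma!$ is invertible in $V$. Hence $D_L$ splits over a tame extension of $L$. Such an extension does not change the wild inertia group, so we may assume that $D_L$ consists of rational points. This settles the case $C'\subseteq D$.

In the other case, the points of $D_L\cup\infty$ extend to sections of $\mathbf P^1_V$. Blow up points where two sections meet until they are disjoint. Each centre is a smooth point of the special fibre, since it lies on a section of a regular model. The special fibre therefore remains a reduced nodal curve. At each maximal point of the boundary of $C'_L$ in this model, $\mathscr F$ is tamely ramified by the definition of tameness. The second case of 2.3 concludes the proof. $\square$

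**2.5. Corollary.** *Let $f$ be admissible, $B$ convex and $0\le e\le n$. Put*
$$Z=X_B(f)_{S'}\cap\{l_1=\dots=l_e=0\}.$$
*Then the sheaves $\mathrm R^i(Z\to S')_!\mathbb Z/m$ are lisse. So are the sheaves $\mathrm R^i(X_B(f)\to S)_!\mathbb Z/m$.*

*Proof.* Decompose $\mathbf P^n$ into the affine spaces $\{x_0=\dots=x_{j-1}=0,\ x_j\ne0\}$. Embed the $j$-th one in $\mathbf A^{n+1}$ by setting $x_j=1$. Each piece of $Z$ becomes a locally closed union of cells, since $\mathscr P_{n+1}$ is steady on cells. The extension by zero of $\mathbb Z/m$ from such a piece is tame and lisse on every cell. Apply 2.4 $n+1$ times, then excision.

For the last assertion, take $e=0$. A constructible sheaf on a trait is lisse exactly when its specialization map is bijective, and this can be checked after the surjective base change $S'\to S$. $\square$

**2.6.** *Proof of Theorem A.* A constructible sheaf on a Noetherian scheme is lisse if its pullback to every trait is lisse (see [Orgogozo 2019, 2.3.2]). A morphism from a trait to one of the strata is an admissible configuration. Apply 2.5. $\square$

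## 3. Direct image by an open immersion

In this section $R$ is a complete discrete valuation ring with algebraically closed residue field, and $f$ is admissible over $R$. Let $s$ be the closed point of $S$ and $\bar\eta$ a geometric generic point. Put $P=\mathbf P^n_S$, and let $\ell$ be a prime invertible on $S$.

For $K\in D^b_c(P,\mathbb F_\ell)$, let $\Psi K$ be the complex of nearby cycles and $\Phi K$ the cone of $K|_{P_s}\to\Psi K$. These complexes are constructible [Th. finitude, 3.2]. They commute with smooth pullback and proper direct image [SGA 7 XIII, 2.1.7].

**3.1. Lemma.** *If $K$ is the extension by zero to $P$ of the constant sheaf $\mathbb F_\ell$ on $X_B(f)$, then $\Phi K=0$.*

*Proof.* Suppose that the closure of the support of $\Phi K$ is nonempty, of dimension $e$. Put $A=\operatorname{Spec}R[u]$, and let $\xi$ be the generic point of $A_s$. The localization of $A$ at $\xi$ is $S'$.

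Let $\Gamma\subset P\times_SA$ be defined by $l_1=\dots=l_e=0$. The projection $p_1:\Gamma\to P$ is a vector bundle, and $p_2:\Gamma\to A$ is proper.

By 2.5, the complex $M=\mathrm Rp_{2\star}p_1^\star K$ has lisse cohomology on $S'$. Since $A$ is smooth over $S$, we get $(\Phi M)_{\bar\xi}=0$. On the other hand,
$$(\Phi M)_{\bar\xi}=\mathrm R\Gamma(\Lambda,\Phi K),$$
where $\Lambda$ is the geometric generic linear subspace of codimension $e$ in $P_s$. This subspace meets the support of $\Phi K$ in a nonempty finite set. So the right side is nonzero, a contradiction. $\square$

**3.2. Lemma.** *Let $h:U\hookrightarrow P$ be an affine open immersion and $L\in D^b_c(U,\mathbb F_\ell)$. If $\Phi(h_!L)=0$, then $\Phi(\mathrm Rh_\star L)=0$.*

*Proof.* We use two known results.

(a) For the perverse t-structure on $S$-schemes of finite type, the functor $\Phi[-1]$ is t-exact, and so are $h_!$ and $\mathrm Rh_\star$ (Gabber; [Illusie 1994, 4.6], [Illusie 2003, §2]).

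(b) Over an algebraically closed field, $h_!$ and $\mathrm Rh_\star$ induce the same map on Grothendieck groups of constructible sheaves [Laumon 1981]. The case of $\mathbb F_\ell$ follows from the $\ell$-adic one, since reduction is surjective on Grothendieck groups by Brauer's theory.

By (a), the hypothesis passes to the perverse cohomology sheaves of $L$. We may therefore assume that $L$ is perverse, and then $\Phi(\mathrm Rh_\star L)[-1]$ is perverse.

A nonzero perverse sheaf has a nonzero stalk concentrated in one degree. Let $K$ be the cone of $h_!L\to\mathrm Rh_\star L$, so that $\Phi K=\Phi(\mathrm Rh_\star L)$. It is enough to show that, at every closed point $x$ of $P_s$,
$$\chi((\Psi K)_x)=\chi(K_x)=0.$$

By (b), the class of $K$ vanishes on $P_{\bar\eta}$, hence already over a finite extension of $\eta$. This gives $\chi((\Psi K)_x)=0$.

If $x\in U$, then $K_x=0$. Otherwise $K_x=(\mathrm Rh_\star L)_x$. Write $i$ for the inclusion of the special fibre and $G$ for the inertia group. There is a distinguished triangle
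$$(\mathrm Rh_{s\star}\,i^!L)_x\to(\mathrm Rh_\star L)_x\to\mathrm R\Gamma\big(G,(\Psi\,\mathrm Rh_\star L)_x\big)\xrightarrow{+1}.$$
The first term has Euler characteristic zero by (b), as $x\notin U_s$. So does the third: a finite $\mathbb F_\ell[G]$-module has $\mathrm H^0$ and $\mathrm H^1$ of the same dimension, and no higher cohomology. $\square$

**3.3. Proposition.** *Let $X=X_B(f)$, and let $m$ be invertible on $S$. The restriction maps*
$$\mathrm R\Gamma(X_{\bar\eta},\mathbb Z/m)\leftarrow\mathrm R\Gamma(X,\mathbb Z/m)\to\mathrm R\Gamma(X_s,\mathbb Z/m)$$
*are isomorphisms.*

*Proof.* By dévissage we may take $m=\ell$. Let $B^+$ be the set of subsets that contain a member of $B$, and put $B'=B^+\smallsetminus B$. Both are stable under enlarging subsets, so $X=X_{B^+}\smallsetminus X_{B'}$ is a difference of closed sets.

The complement of $X_{B'}$ is covered by the affine open sets $U_J=\{x:I(x)\subseteq J\}$, for $J\notin B'$. This family is stable under intersection, and each $X\cap U_J$ is of the form $X_{B''}$ with $B''$ convex. By Mayer–Vietoris, we may assume that $X$ is closed in $U=U_J$.

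Let $L$ be the constant sheaf on $X$, viewed on $U$. By 3.1 and 3.2, $\Phi(\mathrm Rh_\star L)=0$. Proper base change then gives
$$\mathrm R\Gamma(X,\mathbb F_\ell)=\mathrm R\Gamma(P_s,\mathrm Rh_\star L)=\mathrm R\Gamma(P_s,\Psi\,\mathrm Rh_\star L)=\mathrm R\Gamma(X_{\bar\eta},\mathbb F_\ell).$$

For the other map, let $\gamma\in\mathrm H^2_s(S,\mathbb F_\ell(1))$ be the class of $s$. If $M$ is a complex on $S$ with $M_s\simeq M_{\bar\eta}$ by specialization, then $M$ is constant, and $\gamma$ induces an isomorphism $M_s\simeq\mathrm R\Gamma_s(S,M)(1)[2]$. Now consider
$$\mathrm R\Gamma(X,\mathbb F_\ell)\to\mathrm R\Gamma(X_s,\mathbb F_\ell)\xrightarrow{\ \gamma\ }\mathrm R\Gamma(X_s,i^!\mathbb F_\ell)(1)[2].$$
Applying the preceding remark to the direct image of $\mathbb F_\ell$ from $X$ shows that the composite is an isomorphism. By 3.1, the remark also applies to the direct images from the strict localizations of $X$ at points of $X_s$. So the second arrow is an isomorphism, and hence so is the first. $\square$

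## 4. Exceptional characteristics

**4.1. The integer $\Delta$.** An integral closed subscheme of $\mathbf A^N_{\mathbb Z}$ is *horizontal* if it dominates $\operatorname{Spec}\mathbb Z$, and *vertical* otherwise. Let $\mathscr W$ be the smallest set of such subschemes that contains $\mathbf A^N_{\mathbb Z}$ and satisfies the following rule:

> If $W\in\mathscr W$ is horizontal and $q\in\mathscr Q$ does not vanish identically on $W$, then the irreducible components of $W\cap V(q)$ belong to $\mathscr W$.

Each application of the rule raises the codimension by one, so $\mathscr W$ is finite. It can be computed by primary decomposition over $\mathbb Z$.

Let $\Delta$ be the product of the primes $p$ such that either $p\le\sigma$ or some vertical member of $\mathscr W$ lies over $p$.

**4.2. Lemma.** *Let $z\in\mathbf A^N_{\mathbb Z}$ have residue characteristic $p\nmid\Delta$, with $p>0$. There is an admissible configuration $\operatorname{Spec}R\to\mathbf A^N$ sending the closed point to $z$, where $R$ is complete of characteristic zero with algebraically closed residue field.*

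*Proof.* Choose $W$ minimal among the members of $\mathscr W$ containing $z$. It is horizontal, since $p\nmid\Delta$. By minimality, each $q\in\mathscr Q$ that vanishes at $z$ vanishes on $W$. So $\mathscr Q$ is steady on $\operatorname{Spec}\mathscr O_{W,z}$.

Take a discrete valuation ring dominating $\mathscr O_{W,z}$ [ÉGA II, 7.1.7], and extend it to a complete one with algebraically closed residue field. Finally, $\sigma!$ is invertible because $p>\sigma$. $\square$

**4.3. Heights.** For an integral closed subscheme $Z\subseteq\mathbf P^N_{\mathbb Z}$, let $h(Z)$ be its Faltings height for $\mathscr O(1)$ with the Fubini–Study metric. Extend $h$ linearly to cycles. We need the following facts from [Bost, Gillet and Soulé 1994, §§3.1–3.3].

(a) One has $h(Z)\ge0$. If $Z$ lies over $p$, then $h(Z)=\deg(Z)\log p$.

(b) One has $h(\mathbf P^N_{\mathbb Z})=\frac12\sum_{k=1}^N\sum_{j=1}^k\frac1j\le N^2$.

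(c) If $Z$ is horizontal and $G$ is an integral form that does not vanish identically on $Z$, then
$$h(\operatorname{div}(G|_Z))\le\deg(G)\,h(Z)+\deg(Z_{\mathbb Q})\log|G|.$$

Inequality (c) is the induction formula for heights, combined with the bound $\|G\|\le|G|$ on $\mathbf P^N(\mathbb C)$.

**4.4. Proposition.** *One has $\log\Delta\le\mu^{N+2}\le\tau^{20^{n+1}N}$.*

*Proof.* Consider the closures in $\mathbf P^N_{\mathbb Z}$ of the members of $\mathscr W$ of codimension $j$. Let $h_j$ be the sum of their heights and $\delta_j$ the sum of the degrees of their generic fibres.

The closure of a member of codimension $j+1$ is a component of $\operatorname{div}(G|_{\overline W})$, where $W$ is a horizontal member of codimension $j$ and $G$ is the homogenization of some $q\in\mathscr Q$. By Bézout's theorem, 4.3 (a) and (c), and the bounds of 1.4,
$$\delta_{j+1}\le\mu\,\delta_j,\qquad h_{j+1}\le\mu\,(h_j+\delta_j).$$
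Since $\delta_0=1$ and $h_0\le N^2$, we obtain $\delta_j\le\mu^j$ and $h_j\le(N^2+j)\mu^j$.

Codimensions are at most $N+1$, and a vertical member over $p$ has height at least $\log p$. The product of the primes up to $\sigma$ is at most $4^\sigma$. Therefore
$$\log\Delta\le2\sigma+(N+1)^3\mu^{N+1}\le\mu^{N+2},$$
where we used $(N+1)^3\le\tau^{3n+3}\le\sigma$.

Finally, $N+2\le2N$, and $2\cdot6^{n+1}(n^2+n+3)\le20^{n+1}$ for all $n\ge1$. $\square$

**4.5.** *Proof of Theorem B.* Let $z\in\mathbf A^N$ be the point below $f$, and let $\tilde f$ be a configuration over $R$ given by 4.2. The varieties $X_B(f)$ and $X_B(\tilde f)_s$ become isomorphic over a common algebraically closed extension of $\kappa(z)$.

The coefficients of $\tilde f$ generate a finitely generated field of characteristic zero. Embed its algebraic closure in $\mathbb C$, and let $f'$ be the image of $\tilde f$.

The special and geometric generic fibres of $X_B(\tilde f)$ have the same cohomology, by 2.5 with compact supports and by 3.3 without. These identifications are induced by specialization and restriction maps, so they are compatible with change of $m$. The comparison theorem between étale and singular cohomology [SGA 4 XVI, 4.1] finishes the proof, and 4.4 gives the bound on $\Delta$. $\square$

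## 5. Applications

**5.1.** *Proof of Corollary C.* A closed set defined by forms of degree at most $d$ is also defined by forms of degree exactly $d$. It is then cut out, as a set, by $n+1$ general linear combinations of these. Thus $X=X_B(f)$ with $r=2n+2$. For a hypersurface of degree $d$ we may take $r=1$.

Let $f'$ be given by Theorem B, and put $X'=X_B(f')(\mathbb C)$. Passing to the limit over $m=\ell^k$ gives
$$\mathrm H^i_?(X,\mathbb Z_\ell)\simeq\mathrm H^i_?(X',\mathbb Z)\otimes\mathbb Z_\ell\qquad(\ell\ne p).$$
This proves (i), and gives the value of $C_{n,d}$ in 0.2.

For (ii), realize $\mathbf P^n(\mathbb C)$ as the set of Hermitian projectors of rank one in $\mathbb R^{(n+1)^2}$. On this set, $|f_i'|^2$ is a real polynomial of degree $d$. Effective semialgebraic triangulation [Basu, Pollack and Roy 2006, chapters 5 and 11] gives a triangulation, compatible with all the $V(f'_i)$, that has at most $(2d)^{c_1(n)}$ simplices.

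The groups $\mathrm H^i_c(X',\mathbb Z)$ are those of a pair of subcomplexes. The groups $\mathrm H^i(X',\mathbb Z)$ are those of a subcomplex of the barycentric subdivision. In both cases the boundary matrices have at most $(2d)^{c_2(n)}$ columns, each with at most $2n+1$ nonzero entries, equal to $\pm1$.

The order of the torsion in the cokernel of an integer matrix divides every nonzero minor of maximal order. Hadamard's inequality now gives (ii). This last estimate is the one due to Gabber in [Soulé 1999]. $\square$

**5.2. Varieties over $\mathbb Z$.** For a given variety over $\mathbb Z$, the bound improves by one exponential.

**Proposition.** *Let $f$ be a configuration over $\mathbb Z$ with coefficients of absolute value at most $H$, where $H\ge1$. There is an integer $M\ge1$, with $\log M\le2\mu(1+\log H)$, such that for every prime $p\nmid M$ the isomorphisms of Theorem B hold between $f\otimes\overline{\mathbb F}_p$ and $f\otimes\mathbb C$.*

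*Proof.* Let $M$ be the product of $\sigma!$ and of the absolute values of the nonzero integers $q(f)$, for $q\in\mathscr Q$. Each of these is at most $(2H)^\sigma$, which gives the bound. If $p\nmid M$, then $f$ is admissible over the Witt ring of $\overline{\mathbb F}_p$, and we argue as in 4.5. $\square$

**5.3. An example.** For $(n,d)=(2,1)$, Theorem B gives $\log\log\Delta=O(r\log r)$. This is optimal up to the factor $\log r$, as von Staudt's classical construction shows.

**Proposition.** *Suppose that the conclusion of Theorem B holds for $(n,d)=(2,1)$ with an integer $\Delta'\ge1$ in place of $\Delta$. Then every odd prime $p\le2^{(r-5)/6}$ divides $\Delta'$. In particular, $\log\Delta'\gg2^{r/6}$ for large $r$.*

*Proof.* Choose integers $1=t_0<\dots<t_k=p$ with $t_{i+1}\in\{2t_i,t_i+1\}$ and $k\le2\log_2p$. Let $T\subseteq\mathbb F_p$ be the set of their classes. It contains $0$ and $1$.

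In the plane over $\overline{\mathbb F}_p$, take the line at infinity, the line $E:x=y$, and for $t\in T$ the lines
$$X_t:x=t,\qquad Y_t:y=t,\qquad D_t:x+y=t.$$
These are $3k+5\le r$ distinct lines. Add further distinct lines to obtain a configuration $f$.

Suppose that $p\nmid\Delta'$. The groups $\mathrm H^0(X_{\{I\}},\mathbb Z/2)$ detect which sets $I$ occur as $I(x)$. So there are distinct complex lines with the same concurrences. We keep the same names for them.

Choose affine coordinates in which $X_0$, $Y_0$ and $E$ have the same equations as before. Since $X_t$, $Y_t$ and $E$ are concurrent, we have $X_t:x=v(t)$ and $Y_t:y=v(t)$ for some function $v:T\to\mathbb C$, with $v(0)=0$ and $v(1)\ne0$.

The line $D_1$ passes through $(v(1),0)$ and $(0,v(1))$. The line $D_t$ is parallel to it and passes through $(v(t),0)$, so its equation is $x+y=v(t)$.

Whenever $t$, $t'$ and $t+t'$ lie in $T$, the concurrence of $X_t$, $Y_{t'}$ and $D_{t+t'}$ gives $v(t+t')=v(t)+v(t')$. By induction, $v(t_i)=t_i\,v(1)$. For $i=k$ this reads $0=p\,v(1)$, a contradiction.

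The last assertion follows from Chebyshev's estimate. $\square$

This is an obstruction to the transfer theorem only. The Betti numbers of line arrangements are independent of $\ell$ in every characteristic.
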